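\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathsf A}
\newcommand{\T}{\mathsf T}
\newcommand{\LL}{\mathsf L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\CI}{\mathcal I}
\newcommand{\CN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}
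\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Genus zero Gromov--Witten theory of $K3^{[n]}$]{Descendent Integrals and the Genus Zero Gromov--Witten Theory of Hilbert Schemes of $K3$ Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a closed formula for the reduced genus zero Gromov--Witten invariants of the Hilbert scheme of $n$ points on a $K3$ surface. It holds for every $n$, any number of markings, arbitrary insertions, and curve classes of any divisibility. It determines the big reduced quantum cohomology of every hyperk\"ahler variety of $K3^{[n]}$-type. We use quasimaps to express the invariants as descendent integrals, and Markman's universality to show that descendent integrals are Gaussian.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Gromov--Witten invariants}
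Let $S$ be a complex projective $K3$ surface and let $n\ge1$. We endow $\Lambda=H^*(S,\C)$ with the Mukai pairing
\[
\big((r,D,s),(r',D',s')\big)=D\cdot D'-rs'-r's .
\]
The ideal sheaves parametrized by $S^{[n]}$ have Mukai vector $v=(1,0,1-n)$. The \emph{descendents} of a perfect complex $E$ on a product $T\times S$ are defined by
\[
\ch(E)\sqrt{\td_S}=\sum_{k\ge0}\tau_k(E),\qquad \tau_k(E)\in H^{2k}(T)\otimes\Lambda .
\]
Let $I_{\mathcal Z}$ be the universal ideal sheaf. A map $f\colon C\to S^{[n]}$ has class $\beta+mA$ if $\int_Cf^*\tau_1(I_{\mathcal Z})=-(0,\beta,m)$. For $n\ge2$ the class $A$ is that of the exceptional curve, and for $n=1$ only $m=0$ occurs. The moduli space of genus zero stable maps with $N$ markings has a reduced virtual class of dimension $2n-2+N$. In this paper we evaluate the invariants
\begin{equation}\label{GW}
\langle t_1,\dots,t_N\rangle_{\beta+mA}=\int_{[\overline M_{0,N}(S^{[n]},\beta+mA)]^{\red}}\prod_{i=1}^N\ev_i^*(t_i).
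\end{equation}

Their study was begun by Oberdieck \cite{O1}, who treated $n=2$ and evaluated several special series for all $n$. A formula for $N=2$ is conjectured in \cite{O1,vIOP}. For $N\le3$, Oberdieck proved a multiple cover formula \cite{O4} and showed that the generating series are quasi-Jacobi forms \cite{O5}. This determines the three-point invariants up to finitely many unknown coefficients for each $n$.

\subsection{Descendents}
We regard a sequence $\tau=(\tau_0,\tau_1,\dots)$ in $\Lambda$ as the linear map
\[
\tau\colon\C[u]\to\Lambda,\qquad u^k/k!\mapsto\tau_k .
\]
Its translate by $\sigma$ is $(\T_\sigma\tau)(\phi)=\tau(\phi(u+\sigma))$. Tensoring $E$ with a line bundle from $T$ translates $\tau(E)$ by the first Chern class of that bundle.

Let $\D$ be the ring of translation invariant polynomial functions of $\tau$, where $\tau_0=v$ is fixed and $\tau_k$ has degree $k$. An arbitrary polynomial $t$ gives the invariant polynomial
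\[
\tilde t(\tau)=t(\T_{-\rk\tau_1}\tau),
\]
and $t$ and $\tilde t$ take the same value on $\tau(I_{\mathcal Z})$. Since descendents generate the cohomology \cite{M1}, evaluation is a surjection $\D\to H^*(S^{[n]},\C)$. We therefore take the insertions in \eqref{GW} from $\D$.

\subsection{The formula}
Let $\Delta=q\prod_{k\ge1}(1-q^k)^{24}$ and
\[
\Theta(\xi)=(e^{\xi/2}-e^{-\xi/2})\prod_{k\ge1}\frac{(1-q^ke^{\xi})(1-q^ke^{-\xi})}{(1-q^k)^2},\qquad
\A(\xi)=\frac{\Theta'(\xi)}{\Theta(\xi)} .
\]
The function $\A$ is odd, has period $2\pi i$, and satisfies $\A(\xi+\log q)=\A(\xi)-1$. Introduce variables $p=e^\zeta$ and $b$, put $a=1-b$, and set
\[
X(\xi)=a\A(\xi)+b\A(\xi-\zeta),\qquad \omega(\xi)=\A(\xi-\zeta)-\A(\xi).
\]
We write $R_+=\Res_{\xi=\zeta}$ and $R_-=-\Res_{\xi=0}$.

A \emph{Gaussian expectation} on a polynomial ring is a linear functional $\E$ such that $\E e^{\ell}=\exp(\E\ell+\frac12\Cov(\ell,\ell))$ for linear forms $\ell$, where $\Cov$ is a symmetric bilinear form. No positivity is required. The value on any polynomial is a finite sum given by Wick's rule. For $w\in\Lambda$, let $\E_w$ be the Gaussian expectation in two sequences $\tau^+,\tau^-$ with
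\begin{align}
\E_w\,\tau^\pm(\phi)&=R_\pm\big[\phi(X)(\omega v-w)\big],\label{mean}\\
\Cov\big((x,\tau^{\epsilon}(\phi)),(x',\tau^{\epsilon'}(\psi))\big)
&=(x,x')\,R_\epsilon R'_{\epsilon'}\big[\phi(X(\xi))\,\psi(X(\xi'))\,\A'(\xi-\xi')\big].\label{cov}
\end{align}
Here $x,x'\in\Lambda$, and the residue $R'$ in $\xi'$ is taken first. In particular $\tau_0^\pm=v$. For $G\in\D\otimes\D$ define
\[
\Phi_w(G)=\frac{\Theta(\zeta)^{2n-2}}{\Delta}\,\Res_{b=0}\frac{\E_w\,G(\tau^+,\tau^-)}{(ab)^{n+1}} .
\]
The residue is a polynomial in $\A(\zeta)$, its derivatives, and Eisenstein series. We expand in the region $|q|<|p|<1$, and square brackets around a monomial denote its coefficient.

\begin{thm}\label{main}
Let $\beta\ne0$ be an effective class, let $m\in\Z$ and $N\ge1$, and let $t_1,\dots,t_N\in\D$ be homogeneous with $\sum_i\deg t_i=2n-2+N$. Put
\[
G=t_1(\tau^+)\prod_{i=2}^N\big(t_i(\tau^+)-t_i(\tau^-)\big).
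\]
Then
\[
\langle t_1,\dots,t_N\rangle_{\beta+mA}
=(-1)^m\sum_{k|(\beta,m)}k^{N-3}\,\big[q^{\beta^2/2k^2}p^{m/k}\big]\,\Phi_{(0,\beta/k,m/k)}(G).
\]
\end{thm}

\subsection{Consequences}
By \cite[Corollary~2]{O2}, a variety of $K3^{[n]}$-type together with an effective curve class deforms to a pair $(S^{[n]},\beta+mA)$ as in the theorem, with the class remaining of Hodge type. Reduced invariants are constant in such deformations.

\begin{cor}
After parallel transport, Theorem~\ref{main} evaluates all primary reduced genus zero Gromov--Witten invariants of all projective hyperk\"ahler varieties of $K3^{[n]}$-type.
\end{cor}

The case $N=3$ gives the structure constants of the reduced quantum product. The expectation $\E_w$ involves only Mukai pairings, so the sum over $k$ is the multiple cover rule conjectured in \cite{O2}, for these invariants. For $n\ge3$ all invariants of genus at least two vanish for dimension reasons. We do not treat genus one.

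\begin{example}
Let $S$ be elliptic with section $B$ and fiber $F$, and let
\[
\mathsf F(t_1,\dots,t_N)=\sum_{d\ge0}\sum_m\langle t_1,\dots,t_N\rangle_{B+dF+mA}\,q^{d-1}(-p)^m .
\]
The loci of subschemes meeting a fixed fiber and a fixed point have classes
\begin{equation}\label{I}
D=-(F,\tau_1),\qquad I=\tfrac12(\rk\tau_1)^2-\rk\tau_2 .
\end{equation}
No covariances occur among these variables. With $H=q\partial_q\log\Theta(\zeta)$, the expectation is the substitution (see \eqref{Ipm})
\[
D^+=b,\quad D^-=-a,\quad I^+=b^2H-ab\A'(\zeta),\quad I^-=a^2H-ab\A'(\zeta).
\]
So $\mathsf F$ is a single residue whenever the $t_i$ are polynomials in $D$ and $I$. For instance,
\begin{gather*}
\mathsf F(D^n,D^n)=(-1)^{n-1}\frac{\Theta^{2n-2}}{\Delta},\qquad
\mathsf F(DI^{n-1})=\frac{(-\Theta^2\A')^{n-1}}{\Delta},\\
\mathsf F(D,\underbrace{I,\dots,I}_{2n-2})=\frac{(-1)^{n-1}}{n}\binom{2n-2}{n-1}\frac{(q\partial_q\Theta)^{2n-2}}{\Delta}.
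\end{gather*}
These three series agree with the evaluations of \cite{O1}, which are not used in our proof.
\end{example}

\subsection{Plan}
In Section~\ref{sec2} we deduce a Gaussian formula for descendent integrals from the universality theorem of \cite{O3}, which rests on Markman's work \cite{M2}. In Section~\ref{sec3} we write \eqref{GW} as a descendent integral over $S^{[n]}\times S^{[n']}$. This uses the wall-crossing of Nesterov and Zhou \cite{N1,N2,Zh}, and follows \cite{O4} in the analysis of the fixed locus. Additional markings are handled in the spirit of the big $I$-functions of \cite{CK}. In Section~\ref{sec4} we evaluate the integral and prove Theorem~\ref{main}. The theta functions come from an elliptic curve glued from slit planes, a construction modelled on the solution of gauge theory with adjoint matter in \cite{NO}.

\section{Descendent integrals}\label{sec2}

\subsection{The Gaussian formula}
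For $J=\sum_jJ^{(j)}u^j/j!\in\Lambda[u]$ write $(J,\tau)=\sum_j(J^{(j)},\tau_j)$. Given a variable $y$, define $J_k=J_{-k}$ by $J(y(s+s^{-1}))=\sum_kJ_ks^k$. Let $\E^y_v$ be the Gaussian expectation with
\begin{equation}\label{Ey}
\E_v^y\,e^{(J,\tau)}=\exp\Big((v,J_0)-\frac12\sum_{k\ge1}k\,(J_k,J_k)\Big).
\end{equation}
On polynomials of degree $d$ it is a multiple of $y^d$, and it vanishes if $d$ is odd. Put $Y=-y^2$.

\begin{prop}\label{gauss}
For all $n\ge0$ and $t\in\D$ we have $\int_{S^{[n]}}t=[Y^n]\,\E^y_v\,t$.
\end{prop}

Tensoring with a line bundle on $S$ acts on $\Lambda$ by an isometry. Hence the same formula holds for a twist of $I_{\mathcal Z}$, with $v$ replaced by the Mukai vector of the twist.

The cases $n\le1$ can be checked directly. For $n=0$ both sides are the constant term of $t$. For $n=1$ we have
\[
\int_S(x,\tau_1)(x',\tau_1)=c_1(x)\cdot c_1(x'),\qquad \int_S\tau_2=(-1,0,1).
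\]
Put $\rho=\rk\tau_1=-(\pt,\tau_1)$. Substituting $\tilde\tau_1=\tau_1-\rho v$ and $\tilde\tau_2=\tau_2-\rho\tau_1+\rho^2v/2$ into \eqref{Ey} gives the same values. The general case takes three steps.

\subsection{Descendents of divisors and points}
Let $\fa_k(\alpha)$ be the Nakajima operators, with $[\fa_k(\alpha),\fa_l(\alpha')]=-k\delta_{k+l,0}\int_S\alpha\alpha'$ and with $\fa_{-k}$ creating $k$ points. Put $\fa(\alpha)=\sum_{k\ne0}\fa_k(\alpha)s^{-k}$. For classes of positive degree on a $K3$ surface, the formula of Li, Qin and Wang \cite[Theorem~4.6]{LQW} for cup product with a descendent reads
\begin{equation}\label{LQW}
\rk\tau(\phi)=[s^0]\,\phi(\fa(\pt)),\qquad
(\gamma,\tau(\phi))=[s^0]\,\fa(\gamma)\phi(\fa(\pt)),\quad\gamma\in H^2(S).
\end{equation}
For an operator $\Xi$ of cup product we have
\[
\sum_nY^n\int_{S^{[n]}}\Xi=\langle0|\,e^{-y\fa_1(1)}\,\Xi\,e^{-y\fa_{-1}(1)}\,|0\rangle .
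\]
Take $\Xi=e^{(J,\tau)}$ with $J=\gamma(u)+f(u)\pt$ and $\gamma\in H^2(S)[u]$. The operators $\fa_k(\pt)$ commute with everything in \eqref{LQW}. Moving them to the two ends replaces $\fa(\pt)$ by $y(s+s^{-1})$. What remains is
\[
e^{-f_0}\,\langle0|\exp\Big(\sum_{k\ne0}\fa_k(\gamma_k)\Big)|0\rangle
=\exp\Big(-f_0-\frac12\sum_{k\ge1}k(\gamma_k,\gamma_k)\Big),
\]
which is \eqref{Ey}. So the proposition holds for polynomials in the variables $(x,\tau_k)$ with $x\in H^2\oplus H^4$.

\subsection{Universality}
Let $n\ge2$, and let $\bar\tau$ be the translate of $\tau$ with $(v,\bar\tau_1)=0$. By \cite[Theorem~2.9]{O3}, the integral of a polynomial in classes $(x_i,\bar\tau_k)$ depends on the $x_i$ only through the pairings $(v,x_i)$ and $(x_i,x_j)$. For an invariant polynomial we may replace $\bar\tau$ by $\tau$. The expectation \eqref{Ey} depends on the same pairings.

Choose $e_1,e_2\in H^2(S,\Z)$ with $e_i^2=0$ and $e_1e_2=1$, and let $\Lambda'=\{e_1,e_2\}^\perp\subset\Lambda$. The map $\Lambda'\to H^2\oplus H^4$ given by
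\[
1\mapsto e_1+(1-n)\pt,\qquad \pt\mapsto\pt-e_2,\qquad\gamma\mapsto\gamma\quad(\gamma\in H^2\cap\Lambda')
\]
preserves all these pairings. Since it preserves pairings with $v$, it takes invariant polynomials to invariant polynomials. Hence the proposition holds for invariant polynomials in the $(x,\tau_k)$ with $x\in\Lambda'$.

\subsection{Proof of Proposition~\ref{gauss}}
Let $J=r(u)\cdot1+\gamma(u)+f(u)\pt$ with $J(0)=0$, and treat its coefficients as formal variables. We apply both sides of the proposition to $\tilde t$, where $t=e^{(J,\tau)}$, and sum over $n$ with weight $Z^n$. We claim that each of the two series has a logarithm of the form
\begin{equation}\label{shape}
C+\sum_jC_jf^{(j)}+\sum_{i\le j}C_{ij}\,(\gamma^{(i)},\gamma^{(j)}),
\end{equation}
where $C,C_j,C_{ij}$ depend only on $Z$ and $r$. Such an expression is determined by its values for $J\in\Lambda'[u]$, where the two series agree. So the claim finishes the proof.

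For the integrals, the claim is the multiplicativity theorem of Ellingsrud, G\"ottsche and Lehn \cite[Section~4]{EGL}. Their induction applies to arbitrary cohomology classes, and shows on any surface that the integrals are universal polynomials in intersection numbers. The series is multiplicative under disjoint unions, so its logarithm is linear in these numbers.

For the Gaussian side put $J^\sigma(u)=J(u+\sigma)$, so that $\tilde t=\sum_j(-\rho)^j[\sigma^j]e^{(J^\sigma,\tau)}$. Adding a multiple of $u\cdot\pt$ to $J^\sigma$ in \eqref{Ey} gives
\[
\E^y_v\big[(-\rho)^je^{(J^\sigma,\tau)}\big]=(yr_1^\sigma)^j\,e^{nr_0^\sigma+\Gamma},\qquad
\Gamma=-r_0^\sigma-f_0^\sigma+\sum_{k\ge1}k\Big(r^\sigma_kf^\sigma_k-\frac12(\gamma^\sigma_k,\gamma^\sigma_k)\Big).
\]
The series is therefore $\sum_{n,j}[Y^n\sigma^j]\,(Ze^{r_0^\sigma})^n(yr_1^\sigma)^je^{\Gamma}$. By Lagrange--Good inversion it equals $e^\Gamma$ divided by the Jacobian of the system
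\[
Y-Ze^{r_0^\sigma}=0,\qquad \sigma-yr_1^\sigma=0,
\]
both evaluated at the solution $(Y,\sigma)$. The solution and the Jacobian depend only on $Z$ and $r$. This gives \eqref{shape}. \qed

\section{From stable maps to descendent integrals}\label{sec3}

\subsection{Statement}
Let $\beta\in\mathrm{Pic}(S)$ be any class and let $n'\ge0$. On $S^{[n]}\times S^{[n']}\times S$ consider
\[
\CE=I_{\mathcal Z},\qquad \CE'=I_{\mathcal Z'}\otimes\CO(-\beta).
\]
The Mukai vector $w$ of $\CE'$ satisfies
\begin{equation}\label{pairings}
w^2=2n'-2,\qquad (v,w)=n+n'-2-\beta^2/2 .
\end{equation}
We write $\chi(-,-)$ for $R\Hom$ along $S$, and put $V=\chi(\CE',\CE)$ and $e(V,h)=\sum_ih^{\rk V-i}c_i(V)$. For $G\in\D\otimes\D$ define
\begin{equation}\label{Iw}
\CI_w(G)=\Res_{h=0}\int_{S^{[n]}\times S^{[n']}}c(T_{S^{[n']}})\,\frac{e(V^\vee,1-h)}{e(V,h)}\,G(\tau^+,\tau^-),
\end{equation}
where
\begin{equation}\label{taupm}
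\mu=\T_h\tau(\CE),\quad\nu=\tau(\CE'),\qquad \tau^+=\mu,\quad\tau^-=\mu-\nu+\T_1\nu .
\end{equation}
For vectors $w$ of rank one with $w^2<-2$ we set $\CI_w=0$.

\begin{prop}\label{reduction}
In the situation of Theorem~\ref{main}, let $w_k=v-(0,\beta/k,m/k)$. Then
\[
\langle t_1,\dots,t_N\rangle_{\beta+mA}=(-1)^{N-1}\sum_{k|(\beta,m)}k^{N-3}(-1)^{m-m/k}\,\CI_{w_k}(G).
\]
\end{prop}

\subsection{Wall-crossing}
A quasimap to $S^{[n]}$ is a flat family $\F$ of sheaves on $S$ over a nodal curve, which defines a map to $S^{[n]}$ away from finitely many smooth unmarked points. For a family of quasimaps with universal curve $\pi$ and for $t\in\D$, put
\[
\kappa(t)=\pi_*\,t(\tau(\F)).
\]
This class commutes with base change and does not depend on the normalization of $\F$. For stable maps it also commutes with forgetting markings. Since the forgetful map is the universal curve and the reduced class pulls back along it,
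\begin{equation}\label{kappa}
\langle t_1,\dots,t_N\rangle_{\beta+mA}=\int_{[\overline M_{0,1}(S^{[n]},\beta+mA)]^{\red}}\alpha,\qquad
\alpha=\ev^*(t_1)\prod_{i=2}^N\kappa(t_i).
\end{equation}

Let $\C^*$ act on $\PP^1$ with character $\ft$ on $T_0\PP^1$, and let $z=c_1(\ft)$. Let $\mathcal F$ be the scheme of invariant ideal sheaves on $S\times\PP^1$ of class $\beta+mA$ whose restriction to $S\times(\PP^1\setminus0)$ is pulled back from a point of $S^{[n]}$. It is a union of components of the fixed locus of the Hilbert scheme of curves. Let $N^{\mathrm{vir}}$ be its virtual normal bundle for the Donaldson--Thomas obstruction theory.

We use the following results of Nesterov \cite[Section~6]{N1}, \cite[Section~3]{N2}, which build on Zhou's master space \cite{Zh}. Reduced classes are those of Kiem and Li \cite{KL} for Nesterov's surjective semiregularity cosection, and virtual localization is applied to them as in \cite{N2}.

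\begin{enumerate}
\item[(a)] The spaces $Q^\epsilon$ of $\epsilon$-stable one-pointed genus zero quasimaps of our class are proper. For large $\epsilon$ we recover the space of stable maps with its reduced class. The walls are $\epsilon=1/d_0$ with $1\le d_0\le d$, where $d$ is the degree of the class.
\item[(b)] Each wall has a proper master space with a $\C^*$-action, an equivariant universal quasimap and an equivariant reduced class. For $d_0<d$, two of its fixed loci are the spaces on the two sides of the wall, one of them up to a modification compatible with virtual classes. Their normal bundles are line bundles of weights $\pm1$, and the action on their universal quasimaps is trivial. The other fixed loci parametrize quasimaps with tails of degree $d_0$. These have at least two parts of non-zero degree, each supplying a cosection, and their reduced classes vanish.
\item[(c)] For $d_0=d$, the fixed loci are the last non-empty $Q^\epsilon$, with normal line bundle of weight $-z$, and $\mathcal F$, with virtual normal bundle $N^{\mathrm{vir}}-\ft$. Over $\mathcal F$ the universal curve is $\PP^1$ with the above action, marked at $\infty$. (This is the geometry behind \cite[Theorem~6.6]{N1}.)
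\end{enumerate}

The class $\alpha$ is built from the universal quasimap, so it is an equivariant class on each master space. Its integral there is a polynomial in $z$. Take the coefficient of $z^{-1}$ in the localization formula. By (b), the integral of $\alpha$ over $Q^\epsilon$ does not change at the walls $d_0<d$. By (c), and by localization on $\PP^1$ for the classes $\kappa(t_i)$, we obtain
\begin{equation}\label{loc}
\langle t_1,\dots,t_N\rangle_{\beta+mA}=[z^{-2}]\int_{[\mathcal F]^{\red}}\frac{t_1(\F_\infty)}{e(N^{\mathrm{vir}})}\prod_{i=2}^N\frac{t_i(\F_0)-t_i(\F_\infty)}{z}.
\end{equation}
Here $\F_0$ and $\F_\infty$ are the equivariant restrictions to the two fixed fibers.

\subsection{The fixed locus}
Let $x$ be the coordinate on $\PP^1\setminus\infty$. A point of $\mathcal F$ is an ideal $\bigoplus_{i\ge0}E_ix^i$, given by a flag of non-zero ideal sheaves
\[
E_0\subset E_1\subset\dots\subset E_l=E_{l+1}=\dots=E,\qquad E\in S^{[n]} .
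\]
Call $i$ a \emph{step} if $E_i\ne E_{i+1}$. The steps are constant on connected components. The next lemma is the second cosection argument of \cite{PT,O4}.

\begin{lemma}
The reduced class of a component with at least two steps is zero.
\end{lemma}

\begin{proof}
The invariant part of $R\Hom(\F,\F)$ can be computed on $S\times(\PP^1\setminus\infty)$, since the local cohomology along the fiber at $\infty$ has no invariants. This gives an exact sequence
\[
\Ext^2(\F,\F)^{\C^*}\to\bigoplus_{i\le l}\Ext^2(E_i,E_i)\to\bigoplus_{i<l}\Ext^2(E_i,E_{i+1}),
\]
whose second map takes differences of consecutive terms. The trace identifies each $\Ext^2(E_i,E_i)$ with $\C$, and the obstruction space is the subspace on which the trace on $E_l$ vanishes. At a step we have $\Ext^2(E_i,E_{i+1})=\Hom(E_{i+1},E_i)^*=0$. Hence the traces at two steps define cosections $\rho_1,\rho_2$ which are independent at every point.

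Consider the closed subset where the semiregularity cosection is a linear combination of $\rho_1$ and $\rho_2$. The coefficients are regular functions on this projective set, so they take finitely many values. A general constant combination of $\rho_1,\rho_2$ is therefore independent of the semiregularity cosection everywhere. By \cite{KL} the virtual cone is supported in the kernels of both, and the reduced class vanishes.
\end{proof}

\subsection{Proof of Proposition~\ref{reduction}}
A component with one step parametrizes flags $E_0=\dots=E_{k-1}=E'\subsetneq E$, where $k$ divides $(\beta,m)$ and $E'$ has Mukai vector $w=w_k$. For this $w$ the complex $V$ has a resolution $V_0\to V_1$ by vector bundles, because $\Ext^2(E',E)=0$. The locus of these flags is the zero scheme $P\subset\PP(V_0)$ of $\CO(-1)\to V_1$, and its universal sheaves are $E=\CE$ and $E'=\CE'(-1)$; see \cite{GT}.

In $K$-theory put $B=E-E'$. Then $\F=E'+B\otimes\CO(-k[0])$, and
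\[
\chi(\PP^1,\CO(k[0]))=\sum_{j=0}^k\ft^j,\qquad\chi(\PP^1,\CO(-k[0]))=-\sum_{j=1}^{k-1}\ft^{-j}.
\]
The virtual tangent bundle is $2\CO-R\Hom(\F,\F)$, and the reduced one has a further summand $\CO$. The fixed and moving parts of the latter are
\[
T_{S^{[n]}}+T_{S^{[n']}}+V(1)-\CO,\qquad
N^{\mathrm{vir}}=-\chi(B,E')\sum_{j=1}^k\ft^j+\chi(E',B)\sum_{j=1}^{k-1}\ft^{-j}.
\]
By Siebert's formula \cite{Si}, a virtual class on a projective scheme depends only on the scheme and the $K$-class of the virtual tangent bundle. The same holds for a reduced class, which is computed from the Segre class of the same cone. So $[P]^{\red}$ is the localized Euler class of $V_1(1)$. With $h=c_1(\CO(1))$, pushforward to $S^{[n]}\times S^{[n']}$ is then $g(h)\mapsto\Res_{h=0}g(h)/e(V,h)$.

By Serre duality, $\chi(E',B)=\chi(B,E')^\vee$. Its rank is congruent to $m/k$ modulo $2$. Hence
\[
\frac1{e(N^{\mathrm{vir}})}=(-1)^{(k-1)m/k}\,e\big(\chi(B,E')\ft^k\big),\qquad
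\chi(B,E')=V^\vee(-1)+T_{S^{[n']}}-2\CO .
\]
Finally, up to tensoring with line bundles,
\[
\F_\infty=\CE(1),\qquad\F_0=\CE(1)-\CE'+\CE'\ft^k .
\]
After multiplication by $z^{N-1}$, the contribution of $P$ to the integral in \eqref{loc} is a function of $kz$, homogeneous of degree $N-3$. At $kz=1$ it equals $(-1)^{(k-1)m/k}(-1)^{N-1}\CI_{w}(G)$. \qed

\section{Evaluation of the integrals}\label{sec4}

The following evaluation holds for all $\beta$ and $n'$ in \eqref{Iw}.

\begin{thm}\label{eval}
For all $G\in\D\otimes\D$ we have
\[
\CI_w(G)=-(-1)^{(v,w)}\big[q^{w^2/2}p^{-(v,w)}\big]\,\Phi_w(G).
\]
\end{thm}

\subsection{Completing the square}
We view $\mu$ and $\nu$ in \eqref{taupm} as $\Lambda$-valued distributions supported at $h$ and at $0$, where $0<h<1$. Put
\[
\LL(\mu,\nu)=\iint\log|u-u'|\,\big(\mu(du),\nu(du')\big).
\]
Grothendieck--Riemann--Roch gives $e^h\ch(V)=-\iint e^{u-u'}(\mu(du),\nu(du'))$, and likewise for $T_{S^{[n']}}=2\CO-\chi(\CE',\CE')$. Therefore
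\[
c(T_{S^{[n']}})\frac{e(V^\vee,1-h)}{e(V,h)}=e^K,\qquad
K=\LL(\nu,\T_1\nu)+\LL(\mu,\nu)-\LL(\mu,\T_1\nu).
\]
The series $e^K$ in the descendents has coefficients in $\mathcal R=\C[h^{\pm1},(1-h)^{-1}]$. The product $e^KG$ is invariant under simultaneous translation of $\mu$ and $\nu$, while translation of $\mu$ alone is generated by $\partial_h$. So its residue in $h$ is invariant under both translations, and we may apply Proposition~\ref{gauss} to each factor. With $Y_i=-y_i^2$,
\begin{equation}\label{twogauss}
\CI_w(G)=\Res_{h=0}\,[Y_1^nY_2^{n'}]\ \E_v^{y_1}\E_w^{y_2}\big[e^KG\big].
\end{equation}

To compute this expectation, consider measures
\[
\mu=\Big(v+\sum_{k\ge1}\mu_k\cos k\theta\Big)\frac{d\theta}\pi,\qquad u=h+2y_1\cos\theta,
\]
on the interval $I_1=[h-2y_1,h+2y_1]$. Under $\E_v^{y_1}$ the $\mu_k$ are independent and centered, with covariance $-k$ times the Mukai pairing. From $\log|u-u'|=\log y_1-\sum_k\frac2k\cos k\theta\cos k\theta'$ we get
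\[
-\LL(\mu,\mu)=-v^2\log y_1+\sum_{k\ge1}\frac{(\mu_k,\mu_k)}{2k}.
\]
Thus $y_1^{-v^2}\E_v^{y_1}$ is the formal Gaussian integral with weight $e^{-\LL(\mu,\mu)}$. In the same way $\nu$ is a measure of mass $w$ on $I_2=[-2y_2,2y_2]$. With sources $J^\pm\in\Lambda[u]$, the total exponent is
\begin{equation}\label{action}
K-\LL(\mu,\mu)-\LL(\nu,\nu)+\sum_\pm(J^\pm,\tau^\pm)
=\sum_\pm\Big((J^\pm,\tau^\pm)-\frac12\LL(\tau^\pm,\tau^\pm)\Big).
\end{equation}
A Gaussian integral is the exponential of the critical value divided by the square root of a determinant. Our quadratic form is a scalar form tensored with the Mukai pairing, which has rank $24$. Hence
\begin{equation}\label{square}
Y_1^{-v^2/2}Y_2^{-w^2/2}\,\E_v^{y_1}\E_w^{y_2}\big[e^KG\big]
=\delta^{-12}M^{-v^2/2}(-P)^{(v,w)}Q^{-w^2/2}\,\E'G ,
\end{equation}
where
\[
\delta,\qquad M/Y_1,\qquad Q/Y_2,\qquad P\cdot(h-1)/h
\]
are universal series in $\mathcal R[[Y_1,Y_2]]$ with constant term $1$. The expectation $\E'$ is Gaussian. The value of $\tau^\pm$ at the critical point is an affine function of the sources; its constant part is the mean of $\E'$ and its linear part is the covariance.

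Modulo any power of $(y_1,y_2)$ this computation involves finitely many variables. The series also converge for fixed $h$ and small $y_i$. Indeed, if $|y_i|\le y$, the coefficient in $K$ of a product of modes $k$ and $l$ is $O((Cy)^{k+l})$ for some constant $C$. So the linear equations for the critical point are solved by a convergent Neumann series, and the resulting $\mu_k,\nu_k$ decay geometrically. We may therefore identify the series by working with small real $y_1,y_2>0$.

\subsection{The elliptic curve}

\begin{prop}\label{curve}
Put $q=Q$ and $p=P$. There is a series
\begin{equation}\label{b}
b=-Y_1\,\partial_h\log P+O(Y_1^2)\ \in\ \mathcal R[[Y_1,Y_2]]
\end{equation}
such that $M=ab/\Theta(\zeta)^2$ and $\E'G=\E_wG$ for all $G\in\D\otimes\D$.
\end{prop}

\begin{proof}
The critical point depends linearly on $v,w,J^\pm$, so we treat these as arbitrary real data. Put
\[
U^\pm(u)=\int\log|u-u'|\,\tau^\pm(du'),\qquad W^\pm(u)=\int\frac{\tau^\pm(du')}{u-u'} .
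\]
By \eqref{action}, the critical point satisfies, for some constants $\lambda_1,\lambda_2$,
\begin{equation}\label{crit}
\begin{aligned}
U^++U^--J^+-J^-&=\lambda_1&&\text{on }I_1,\\
(U^--J^-)(u+1)-(U^--J^-)(u)&=\lambda_2&&\text{on }I_2 .
\end{aligned}
\end{equation}

\emph{Step 1: the curve.} Let $\Sigma^+$ be the $u$-sphere slit along $I_1$, and let $\Sigma^-$ be the $u$-sphere slit along $I_1$, $I_2$ and $I_2+1$. Gluing them crosswise along $I_1$ gives an annulus. Gluing $I_2$ crosswise to $I_2+1$ by translation then gives a curve $\Sigma$ of genus one, with two points $\infty^\pm$.

Uniformize $\Sigma$ by a coordinate $\xi$ which vanishes at $\infty^-$ and has period $2\pi i$ along a counterclockwise loop $\ell$ around $I_2$. Then $e^\xi$ embeds the annulus in $\C^*$ with inner boundary $I_2$. For the moment, let $q$ be the factor which carries the outer boundary to the inner one, and let $p=e^\zeta$ be the image of $\infty^+$.

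The function $u$ has simple poles at $0$ and $\zeta$, say with residues $a$ and $b$. It has period $2\pi i$ and increases by $1$ under $\xi\mapsto\xi-\log q$. So $u-a\A(\xi)-b\A(\xi-\zeta)$ is entire and $2\pi i$-periodic with elliptic derivative, and hence constant. It follows that $a+b=1$ and $u=X+\text{const}$.

\emph{Step 2: mean and covariance.} Define
\[
\eta=W^-du-dJ^-\ \text{ on }\Sigma^-,\qquad\eta=dJ^+-W^+du\ \text{ on }\Sigma^+ .
\]
On the upper and lower side of a slit, $W^\pm$ equals $dU^\pm/du$ minus, respectively plus, $\pi i$ times the density of $\tau^\pm$. The two densities agree on $I_1$, and the densities of $\tau^-$ on $I_2$ and $I_2+1$ are opposite. So \eqref{crit} says that $\eta$ matches along all the gluings. At the ends of the slits the densities have at worst inverse square root singularities, so $\eta$ is holomorphic there.

Thus $\eta$ is a meromorphic differential on $\Sigma$. Its only poles are at $\infty^\pm$, with principal parts $\pm(dJ^\pm-v\,du/u)$, and $\oint_\ell\eta=-2\pi i\,w$. These conditions determine it. Since $\oint_\ell\omega\,d\xi=0$,
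\[
\eta=\Big(\omega v-w+\sum_\pm R'_\pm\big[J^\pm(u(\xi'))\,\A'(\xi-\xi')\big]\Big)d\xi .
\]
By Cauchy's formula, $\tau^\pm(\phi)=R_\pm[\phi(u)\,\eta/d\xi]$. This gives the mean \eqref{mean} and the covariance \eqref{cov}, with $u$ in place of $X$. The translation does not affect $G$.

\emph{Step 3: the critical value.} Let $J^\pm=0$. For a suitable constant, the function
\[
v\log\big|\Theta(\xi-\zeta)/\Theta(\xi)\big|-w\operatorname{Re}\xi+\text{const}
\]
equals $U^-$ on $\Sigma^-$ and $\lambda_1-U^+$ on $\Sigma^+$. We have $U^\pm=v\log|u|+o(1)$ at infinity. Comparing the behaviour at $\infty^+$ and $\infty^-$, and then the values on the two boundaries of the annulus, we find
\[
\lambda_1=v\log\big|ab/\Theta(\zeta)^2\big|-w\log|p|,\qquad\lambda_2=-v\log|p|+w\log|q| .
\]
The critical value of \eqref{action} is $-\frac12(v,\lambda_1)-\frac12(w,\lambda_2)$. Comparison with \eqref{square} gives $|M|=|ab/\Theta^2|$, $|P|=|p|$ and $|Q|=|q|$.

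The numbers $M,P,Q$ are negative. For the other signs, note that conjugation of $u$ acts on the annulus by conjugating $e^\xi$. Its fixed locus consists of two arcs. One runs from the left end of $I_2$ through $\infty^-$ to the right end of $I_2+1$, and $e^\xi>0$ on it. The other runs from the right end of $I_2$ through $\infty^+$ to the left end of $I_2+1$, and $e^\xi<0$ on it. Hence $p<0$. Since the left ends are glued, $q<0$. On both arcs $u$ decreases as it passes through infinity, so $a,b>0$. Finally $\Theta(\zeta)^2<0$ because $p<0$. Thus $M=ab/\Theta^2$, $P=p$ and $Q=q$.

\emph{Step 4: the series $b$.} Let $J^\pm=0$ and $v=0$. By Step~2 the first moment of $\mu$ is $-bw$, so $b$ is a series in $\mathcal R[[Y_1,Y_2]]$. The part of $K$ involving $\mu$ is $(\Omega,\mu)$, where $\Omega$ is the logarithmic potential of $\nu-\T_1\nu$. The critical equation for $\mu_1$ shows that the first moment is $Y_1\Omega'(h)+O(Y_1^2)$. Modulo $Y_1$, the function $\Omega$ is independent of $h$, and $\Omega(h)$ is the derivative of the critical value with respect to $v$, namely $w\log|P|$. This proves \eqref{b}.

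For fixed $h$, both sides of each asserted identity are analytic near $Y_1=Y_2=0$. They agree for all small negative $Y_i$ and all $0<h<1$, so they agree in $\mathcal R[[Y_1,Y_2]]$.
\end{proof}

\subsection{Proof of Theorem~\ref{eval}}
By Proposition~\ref{curve}, $(h,Y_1,Y_2)\mapsto(p,b,q)$ is a formal change of variables
\[
\C((h))[[Y_1,Y_2]]\cong\C((p))[[b,q]].
\]
Here $b/Y_1$ and $q/Y_2$ are units and $p\equiv h/(h-1)$ modulo $(Y_1,Y_2)$, so the change preserves triple residues. Define $\CN\in\C((p))[[b,q]]$ by
\[
\frac{dh\,dY_1\,dY_2}{\delta^{12}\,Y_1^2Y_2^2}=-\CN\,\frac{dp}p\,\frac{db}{(ab)^2}\,\frac{dq}{q\Delta}.
\]
This series is independent of $S,n,w$ and $G$. Equations \eqref{twogauss} and \eqref{square} become
\begin{equation}\label{withN}
\CI_w(G)=-(-1)^{(v,w)}\big[q^{w^2/2}p^{-(v,w)}\big]\ \frac{\Theta^{2n-2}}{\Delta}\Res_{b=0}\frac{\CN\,\E_wG}{(ab)^{n+1}} .
\end{equation}
It remains to prove that $\CN=1$.

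\emph{The constant term.} At $Y_1=0$ the series $\delta$ and $q$ depend only on $Y_2$. By \eqref{b},
\[
\CN_0:=\CN|_{b=0}=\frac{q\Delta}{\delta^{12}Y_2^2}\,\frac{dY_2}{dq}.
\]
Apply \eqref{square} with $y_1=0$, $v=0$ and $G=1$, that is, to $\nu$ alone. Proposition~\ref{gauss} gives $\int_{S^{[n']}}c(T)=[q^{n'-1}]\,\CN_0/\Delta$ for all $n'$. G\"ottsche's formula \cite{G} for the Euler numbers now shows that $\CN_0=1$.

\emph{The higher terms.} Take $G=I(\tau^+)^n-I(\tau^-)^n$ with $I$ as in \eqref{I}. We claim that for every $n'\ge0$ and every even value of $\beta^2$ there is a pair $(S,\beta)$ with $\CI_w(G)=0$.

If $\beta^2\ge-2$, take $\beta$ primitive and effective. Proposition~\ref{reduction} gives $\CI_w(G)=-\langle1,I^n\rangle$, which vanishes by the fundamental class axiom. If $\beta^2<-2$, take $\beta$ orthogonal to an ample class, for instance on a surface with Picard lattice $\langle2\rangle\oplus\langle\beta^2\rangle$. Then neither $\beta$ nor $-\beta$ is effective, so $-V$ is a vector bundle and the integrand of \eqref{Iw} is regular at $h=0$. This proves the claim.

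Since $(\pt,\pt)=0$, the expectation $\E_wG$ is the value of $G$ at the mean. Write $\A(\xi)=\xi^{-1}+g\xi+\cdots$. Taking the residues in \eqref{mean} gives, for $w$ of rank $r$,
\begin{equation}\label{Ipm}
\begin{gathered}
I(\tau^+)=b^2H_r-ab\A'(\zeta),\qquad I(\tau^-)=a^2H_r-ab\A'(\zeta),\\
H_r=\tfrac12\big((\A(\zeta)+r)^2+\A'(\zeta)-3g\big).
\end{gathered}
\end{equation}
The heat equation gives $H_0=q\partial_q\log\Theta$. Here $r=1$, and $H_1=p/(p-1)+O(q)$ is non-zero. In particular $\E_wG$ is the same for all our vectors $w$. By \eqref{pairings}, the exponents in \eqref{withN} run through all Fourier coefficients. Hence for every $n\ge1$,
\begin{equation}\label{string}
\Res_{b=0}\frac{\CN}{(ab)^{n+1}}\Big(b^n(bH_1-a\A')^n-a^n(aH_1-b\A')^n\Big)=0 .
\end{equation}
The residue of $a^{2n-j}b^j/(ab)^{n+1}$ is $1$ for $j=n$ and $0$ otherwise. So \eqref{string} also holds with $1$ in place of $\CN$. If $\CN=1+\CN_nb^n+O(b^{n+1})$, subtracting the two identities gives $\CN_nH_1^n=0$, so $\CN_n=0$. By induction $\CN=1$. \qed

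\subsection{Proof of Theorem~\ref{main}}
It remains to pass from $w$ to $v-w$. Let $G$ be homogeneous, and consider the involution $p\mapsto q/p$ of the annulus $|q|<|p|<1$. It acts by
\[
X(\xi)\mapsto b-X(-\xi),\qquad\omega(\xi)\mapsto1-\omega(-\xi),\qquad\Theta(\zeta)^2\mapsto q^{-1}p^2\,\Theta(\zeta)^2 .
\]
Substitute $\xi\mapsto-\xi$ in \eqref{mean} and \eqref{cov}. Up to translations of $\tau^+$ and $\tau^-$, the involution replaces $w$ by $v-w$ and $u$ by $-u$. It therefore takes $q^{-w^2/2}p^{(v,w)}\Phi_w(G)$ to $(-1)^{\deg G}$ times the same expression for $v-w$. Comparing constant terms,
\[
\big[q^{w^2/2}p^{-(v,w)}\big]\Phi_w(G)=(-1)^{\deg G}\big[q^{(v-w)^2/2}p^{-(v,v-w)}\big]\Phi_{v-w}(G).
\]
Now let $G$ be as in Theorem~\ref{main} and let $w=w_k$. Then $\deg G\equiv N$ and $(v,w_k)\equiv m/k$ modulo $2$. Theorem~\ref{eval} gives
\[
\CI_{w_k}(G)=(-1)^{N-1+m/k}\big[q^{\beta^2/2k^2}p^{m/k}\big]\,\Phi_{(0,\beta/k,m/k)}(G).
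\]
This also holds when $w_k^2<-2$: both sides vanish, because $\Phi_{w_k}(G)$ has at most a simple pole in $q$. Substituting into Proposition~\ref{reduction} proves the theorem. \qed

\begin{thebibliography}{99}

\bibitem{CK} I.~Ciocan-Fontanine, B.~Kim, \emph{Big $I$-functions}, Adv. Stud. Pure Math. \textbf{69} (2016), 323--347.

\bibitem{EGL} G.~Ellingsrud, L.~G\"ottsche, M.~Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. \textbf{10} (2001), 81--100.

\bibitem{GT} A.~Gholampour, R.~P.~Thomas, \emph{Degeneracy loci, virtual cycles and nested Hilbert schemes II}, Compos. Math. \textbf{156} (2020), 1623--1663.

\bibitem{G} L.~G\"ottsche, \emph{The Betti numbers of the Hilbert scheme of points on a smooth projective surface}, Math. Ann. \textbf{286} (1990), 193--207.

\bibitem{vIOP} J.-W.~van Ittersum, G.~Oberdieck, A.~Pixton, \emph{Gromov--Witten theory of K3 surfaces and a Kaneko--Zagier equation for Jacobi forms}, Selecta Math. \textbf{27} (2021).

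\bibitem{KL} Y.-H.~Kiem, J.~Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. \textbf{26} (2013), 1025--1050.

\bibitem{LQW} W.-P.~Li, Z.~Qin, W.~Wang, \emph{Hilbert schemes and $\mathcal W$ algebras}, arXiv:math/0111047.

\bibitem{M1} E.~Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. \textbf{544} (2002), 61--82.

\bibitem{M2} E.~Markman, \emph{On the monodromy of moduli spaces of sheaves on K3 surfaces}, J. Algebraic Geom. \textbf{17} (2008), 29--99.

\bibitem{NO} N.~Nekrasov, A.~Okounkov, \emph{Seiberg--Witten theory and random partitions}, in The Unity of Mathematics, Progr. Math. \textbf{244} (2006), 525--596.

\bibitem{N1} D.~Nesterov, \emph{Quasimaps to moduli spaces of sheaves}, arXiv:2111.11417.

\bibitem{N2} D.~Nesterov, \emph{Quasimaps to moduli spaces of sheaves on a $K3$ surface}, arXiv:2111.11425.

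\bibitem{O1} G.~Oberdieck, \emph{Gromov--Witten invariants of the Hilbert schemes of points of a K3 surface}, Geom. Topol. \textbf{22} (2018), 323--437.

\bibitem{O2} G.~Oberdieck, \emph{Gromov--Witten theory and Noether--Lefschetz theory for holomorphic-symplectic varieties}, arXiv:2102.11622.

\bibitem{O3} G.~Oberdieck, \emph{Universality of descendent integrals over moduli spaces of stable sheaves on $K3$ surfaces}, SIGMA \textbf{18} (2022), 076.

\bibitem{O4} G.~Oberdieck, \emph{Multiple cover formulas for K3 geometries, wall-crossing, and Quot schemes}, Geom. Topol. \textbf{28} (2024), 3221--3256.

\bibitem{O5} G.~Oberdieck, \emph{Holomorphic anomaly equations for the Hilbert scheme of points of a K3 surface}, arXiv:2202.03361.

\bibitem{PT} R.~Pandharipande, R.~P.~Thomas, \emph{The Katz--Klemm--Vafa conjecture for K3 surfaces}, Forum Math. Pi \textbf{4} (2016), e4.

\bibitem{Si} B.~Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius Manifolds, Vieweg, 2004, 341--358.

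\bibitem{Zh} Y.~Zhou, \emph{Quasimap wall-crossing for GIT quotients}, arXiv:1911.02745.

\end{thebibliography}

\end{document}
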